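\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,times,hyperref}

\title{Sharp Distortion Bounds for Euclidean Embeddings of the Ulam Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ME}{\mathcal E}
\newcommand{\MI}{\mathcal I}
\DeclareMathOperator{\lcs}{lcs}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\begin{document}

\begin{abstract}
We show that the least distortion of the Ulam metric on permutations
of $n$ symbols in squared Euclidean space is
$\Theta(\log n/\log\log n)$, and that this is also the best
approximation factor of sketches of constant size. This improves the
upper bound $O(\log n)$ of Charikar and Krauthgamer and meets the lower
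bound of Andoni and Krauthgamer. We also show that the least Euclidean
distortion is $\Theta(\sqrt{n\log\log n})$, and that locality sensitive
hashing for the longest common subsequence has distortion $n^{1-o(1)}$,
where the best lower bound was $\Omega(n^{0.12})$. For the lower bounds
we lift the semidefinite program to a Hamming graph and split it along
the eigenspaces of the Bose-Mesner algebra.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A map $\varrho$ from a finite metric space $(X,d)$ to a Euclidean space
has \emph{distortion} $D$ if
\[
d(x,y) \leq \|\varrho(x)-\varrho(y)\| \leq D\, d(x,y)
\qquad \text{for all $x,y \in X$.}
\]
The smallest such $D$ is written $c_2(X,d)$. Its square is the value of
a semidefinite program \cite{llr-1995}.

We study the \emph{Ulam metric}, the edit distance between
permutations of $n$ symbols. Charikar and Krauthgamer \cite{ck-2006}
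embedded it into $\ell_1$ with distortion $O(\log n)$. This gives the
same bound for squared Euclidean space and for sketches of constant
size. Andoni and Krauthgamer \cite{ak-2010} proved the lower bound
$\Omega(\log n/\log\log n)$ in all three models, and to our knowledge
the gap has stayed open in each of them. A much wider gap is left in
recent work of Chierichetti, Giacchini, Kumar and Tani
\cite{cgkt-2026}. They ask how well the length of a longest common
subsequence can be approximated by collision probabilities of a hash
function, and they place the distortion between $\Omega(n^{0.12})$ and
$O(n/\sqrt{\log n})$.

We close the first gap for squared Euclidean space and for sketches,
where the lower bound turns out to be the truth. We close the second
gap up to a factor $n^{o(1)}$. We also find the order of the least
Euclidean distortion, for which \cite{enflo-1969} and \cite{ck-2006}
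give $\Omega(\sqrt n)$ and $O(\sqrt{n\log n})$. We do \emph{not} close
the gap for $\ell_1$ itself, see Remark~\ref{rem:l1}.

Our starting point is the method of Vallentin \cite{vallentin-2008} for
distance regular graphs. He writes down a dual solution of the
semidefinite program and checks it separately on each eigenspace of the
Bose-Mesner algebra. We have no such algebra for the Ulam metric, so we
borrow the one of a Hamming graph. The resulting certificate also shows
which eigenspaces an optimal embedding has to use.

Section~\ref{sec:results} contains the definitions and the results. A
general lower bound is proved in Section~\ref{sec:lower} and a general
upper bound in Section~\ref{sec:upper}. The three problems are solved
in Section~\ref{sec:examples}.

\section{Statement of Results}
\label{sec:results}

Throughout, $n$ is sufficiently large, logarithms have base $2$, and
$[n] = \{1,\ldots,n\}$. Let $S_n$ be the set of orderings of the
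\emph{symbols} $1,\ldots,n$, and let $x(a) \in [n]$ be the position of
the symbol $a$ in $x \in S_n$. A \emph{common subsequence} of $x$ and
$y$ is a set of symbols which $x$ and $y$ list in the same order. The
largest size of such a set is $\lcs(x,y)$, and the Ulam metric is
\[
d(x,y) = n - \lcs(x,y).
\]
It is the shortest path metric of the graph on $S_n$ in which an edge
moves one symbol to another place.

Besides $c_2(S_n,d)$ we consider three ways of representing $d$.

\begin{example}[Powers of Norms]
For $1 \leq p \leq 2$ let $D_p(n)$ be the least $D$ for which some
$\varrho : S_n \to L_p$ satisfies
\[
d(x,y) \leq \|\varrho(x)-\varrho(y)\|_p^p \leq D\,d(x,y).
\]
Thus $D_1(n)$ is the distortion in $\ell_1$, and
$D_2(n) = c_2(S_n,\sqrt d)^2$ is the distortion in \emph{squared
Euclidean space}. By a theorem of Schoenberg \cite{schoenberg-1938},
$\|\cdot\|_p^p$ is the square of a Hilbert space metric, so
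$D_2(n) \leq D_p(n)$. We allow complex $L_p$; this makes no difference,
because it embeds isometrically into real $L_p$.
\end{example}

\begin{example}[Sketches]
A \emph{sketch} of size $s$ for the threshold $t$ is a random map
$S_n \to \{0,1\}^s$ together with a decision rule. It has
\emph{approximation factor} $\alpha$ if, from the images of $x$ and
$y$, the rule tells $d(x,y) \leq t$ from $d(x,y) > \alpha t$ with
probability at least $2/3$. By \cite{ak-2010}, if $s$ is a constant and
such sketches exist for every $t$, then
$\alpha = \Omega(\log n/\log\log n)$.
\end{example}

\begin{example}[Locality Sensitive Hashing]
Following \cite{ckpt-2019} and \cite{cgkt-2026}, the \emph{LSH
distortion} of the Ulam similarity $\lcs/n$ is the least $D$ for which
there is a random function $H$ on $S_n$ whose collision probability
$\kappa(x,y) = \Pr[H(x) = H(y)]$ satisfies
\begin{equation}
\label{eq:lsh}
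\frac{\lcs(x,y)}{Dn} \leq \kappa(x,y) \leq \frac{\lcs(x,y)}{n}
\qquad \text{for all $x,y \in S_n$.}
\end{equation}
It is at most $n$. The matrix $\kappa$ is positive semidefinite, being
an average of such matrices.
\end{example}

Our two general theorems each depend on a free sequence of scales.

\begin{theorem}
\label{th:lower}
Let $1/2 \leq \theta \leq 1$. Let $\ell_1,\ldots,\ell_{K+1}$ be powers
of two with $\ell_1 \geq 1$, $\ell_{j+1} \geq 8\ell_j$ and
$\ell_{K+1} \leq n$. Then
\[
c_2(S_n,d^\theta)^2 \geq
\frac{K\, n^{2\theta-1}}
{1000\big(1 + 10\sum_{j=1}^K \ell_j^{2\theta}/\ell_{j+1}\big)}.
\]
\end{theorem}

\begin{theorem}
\label{th:upper}
Let $1 < p \leq 2$, let $1 = r_0 < r_1 < \ldots < r_k$ be integers with
$r_k \geq n$, and put $R = \max_j r_j/r_{j-1}$. There is a map
$\varrho : S_n \to L_p$ with
\begin{equation}
\label{eq:upper}
\frac{d(x,y)}{12} \leq \|\varrho(x)-\varrho(y)\|_p^p \leq
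\Big(48k + \frac{96R\sqrt k}{p-1}\Big) d(x,y)
\end{equation}
for all $x,y \in S_n$. If $p = 2$ and $d(x,y) = 1$, then also
\begin{equation}
\label{eq:edge}
\|\varrho(x)-\varrho(y)\|_2^2 \leq
48k + 24\sum_{j=1}^k \frac{r_j}{r_{j-1}^2}.
\end{equation}
\end{theorem}

The two proofs mirror each other. A function in the $k$-th eigenspace
of the Hamming graph looks at $k$ symbols at a time, and so it sees at
most $k$ gaps between them. The lower bound says that one gap can serve
only one range $[\ell_j,\ell_{j+1})$ of scales. The embedding uses
exactly one gap for each range $[r_{j-1},r_j]$, and it measures all
these gaps in a single coordinate. This is why the price $R$ of
measuring them precisely is multiplied by $\sqrt k$ and not by $k$.

Our main results are collected in the next theorem.

\begin{theorem}
\label{th:examples}
\noindent
\begin{enumerate}
\item[(a)] Uniformly for $1 + (\log n)^{-1/4} \leq p \leq 2$ we have
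\[
D_p(n) = \Theta\Big(\frac{\log n}{\log\log n}\Big).
\]
For every threshold there is a sketch of size $O(1)$ with approximation
factor $O(\log n/\log\log n)$, and this order is optimal.
\item[(b)] The least Euclidean distortion is
\[
c_2(S_n,d) = \Theta\big(\sqrt{n\log\log n}\big).
\]
\item[(c)] If a positive semidefinite matrix $\kappa$ satisfies
\eqref{eq:lsh}, then
\[
D \geq n\, 2^{-O((\log n)^{2/3})}.
\]
In particular the LSH distortion of the Ulam similarity is
$n^{1-o(1)}$.
\end{enumerate}
\end{theorem}

In (a) the upper bounds are new, while the lower bounds are due to
\cite{ak-2010}. Two ideas in Section~\ref{sec:lower} also come from
that paper: to rotate blocks at many scales, and to charge a Fourier
component for the scales it notices.

\section{Proof of Theorem~\ref{th:lower}}
\label{sec:lower}

Let $\Sigma$ be a finite ordered set of \emph{labels}. A vertex
$u \in \Sigma^n$ of the Hamming graph gives the label $u_a$ to the
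symbol $a$. Let $x_u \in S_n$ list the symbols by increasing label,
with symbols of equal label in their natural order. Changing one label
moves at most one symbol.

We use the uniform probability measure on $\Sigma^n$ and the following
standard facts, see \cite[Chapter 3.2]{bi-1984} and
\cite[Section 8.3]{odonnell-2014}. Every function $F$ from $\Sigma^n$
to a Euclidean space has an orthogonal decomposition
\begin{equation}
\label{eq:decomposition}
F = \sum_{A \subseteq [n]} F_A,
\end{equation}
where $F_A$ depends only on the coordinates in $A$ and has mean zero in
each of them. The terms with $|A| = k$ add up to the projection of $F$
onto the $k$-th eigenspace of the Bose-Mesner algebra. If $u^a$ arises
from $u$ by choosing $u_a$ afresh, then
\begin{equation}
\label{eq:influence}
\MI(F) := \sum_A |A|\, \|F_A\|^2 =
\frac12 \sum_{a=1}^n \E \|F(u) - F(u^a)\|^2.
\end{equation}
A permutation $g$ of $\Sigma$ acts on all coordinates at once. This
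action respects \eqref{eq:decomposition}, so
\begin{equation}
\label{eq:energy}
\ME(g) := \|F \circ g - F\|^2 = \sum_A \|F_A \circ g - F_A\|^2.
\end{equation}

Let $q$ be the largest power of two with $q \leq n$, and take
$\Sigma = \Z_q = \{0,\ldots,q-1\}$. Intervals of $\Z_q$ are read
cyclically.

\begin{definition}
Let $j \in [K]$ and $i,m \in \Z_q$. The \emph{swap} $s_{j,i}$ exchanges
the intervals $[i,i+\ell_j)$ and $[i+\ell_j,i+2\ell_j)$ by translation.
The \emph{rotation} $c_{j,m}$ shifts the interval
$[m,m+\ell_{j+1}/2)$ cyclically forward by $\ell_j$. Both fix all other
labels.
\end{definition}

The next lemma is the inequality to be checked on the $k$-th
eigenspace.

\begin{lemma}
\label{lem:block}
Every function $\varphi$ from $\Z_q^k$ to a Euclidean space satisfies
\[
\sum_{j=1}^K \frac{1}{\ell_j} \sum_{i \in \Z_q}
\|\varphi \circ s_{j,i} - \varphi\|^2
\leq 32k\|\varphi\|^2 +
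\sum_{j=1}^K \frac{8}{\ell_{j+1}} \sum_{m \in \Z_q}
\|\varphi \circ c_{j,m} - \varphi\|^2.
\]
\end{lemma}

\begin{proof}
By homogeneity we may use the counting measure on $\Z_q^k$. Fix $j$ and
$i$, write $\ell = \ell_j$, $L = \ell_{j+1}$, $s = s_{j,i}$, and put
\[
I = [i,i+\ell), \quad I' = [i+\ell,i+2\ell), \quad
J = [i-L/2,i+L/2).
\]
Call $t \in \Z_q^k$ \emph{isolated in $I$} if it has an entry in $I$
and none in $J \setminus I$, and likewise for $I'$. Call $t$
\emph{crowded} if it has an entry in $I \cup I'$ but is isolated in
neither interval. The involution $s$ exchanges the two kinds of
isolated tuples, permutes the crowded ones, and fixes all others. Hence
\begin{equation}
\label{eq:split}
\|\varphi \circ s - \varphi\|^2 \leq
2\sum_{t \text{ isolated in } I} \|\varphi(st) - \varphi(t)\|^2
+ 4\sum_{t \text{ crowded}} \|\varphi(t)\|^2.
\end{equation}

We begin with the first sum. For each of the $L/4$ values $m$ with
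$i - L/4 < m \leq i$, the interval $C = [m,m+L/2)$ satisfies
$I \cup I' \subseteq C \subseteq J$, because $L \geq 8\ell$. So
$st = c_{j,m}t$ whenever $t$ is isolated in $I$, and we average over
these $m$. A given pair $(m,t)$ then occurs for at most $\ell$ values
of $i$, since $t$ has an entry in $C$ and $I$ must contain all such
entries. After summing over $i$ and dividing by $\ell$, the first term
of \eqref{eq:split} therefore contributes at most
$\frac{8}{L}\sum_m \|\varphi \circ c_{j,m} - \varphi\|^2$.

For the second sum, note that the entries of $t$ cut the cycle $\Z_q$
into at most $k$ \emph{gaps}. If $t$ is crowded, then one of $I$, $I'$
contains an entry of $t$, and $J$ contains an entry outside that
interval. So some gap of length $g < L$ has an endpoint in $I \cup I'$
and crosses one of the three boundaries of $I$ and $I'$. For a given
gap this happens for at most $\min\{4\ell,3g\}$ values of $i$. At most
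one $j$ has $\ell_j \leq g < \ell_{j+1}$, and so
\[
\sum_{j :\, g < \ell_{j+1}} \frac{\min\{4\ell_j,3g\}}{\ell_j}
\leq 4 + \sum_{j :\, \ell_j > g} \frac{3g}{\ell_j} \leq 8.
\]
Altogether the second term of \eqref{eq:split} contributes at most
$4 \cdot 8k\|\varphi\|^2$.
\end{proof}

For $0 \leq r < 2\ell_j$ let $\sigma_{j,r}$ be the product of the swaps
$s_{j,i}$ with $i \equiv r \pmod{2\ell_j}$.

\begin{lemma}
\label{lem:certificate}
Every function $F$ from $\Z_q^n$ to a Euclidean space satisfies
\[
\sum_{j=1}^K \frac{1}{2\ell_j} \sum_{r=0}^{2\ell_j-1} \ME(\sigma_{j,r})
\leq 16\, \MI(F) +
\sum_{j=1}^K \frac{4}{\ell_{j+1}} \sum_{m \in \Z_q} \ME(c_{j,m}).
\]
\end{lemma}

\begin{proof}
The factors of $\sigma_{j,r}$ have disjoint supports, so they act on
functions as commuting orthogonal involutions. On a common eigenvector
their product has eigenvalue $-1$ only if some factor does. Hence
$\ME(\sigma_{j,r}) \leq \sum_{i \equiv r} \ME(s_{j,i})$, which is
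Enflo's inequality \cite{enflo-1969}. Now apply Lemma~\ref{lem:block}
to each $F_A$ with $k = |A|$, and add up using \eqref{eq:influence} and
\eqref{eq:energy}.
\end{proof}

\begin{remark}
The difference of the two sides in Lemma~\ref{lem:certificate} is a
positive semidefinite quadratic form which vanishes on constants. It
plays the role of the dual matrix $Q_\alpha$ in \cite{vallentin-2008}.
\end{remark}

We can now prove the theorem. Let $\varrho$ embed $(S_n,d^\theta)$ with
distortion $D$, and put $F(u) = \varrho(x_u)$. We estimate the three
kinds of terms in Lemma~\ref{lem:certificate}, writing $\ell = \ell_j$.
First, \eqref{eq:influence} gives $\MI(F) \leq nD^2/2$.

Next, discard the last $\ell$ labels of the interval rotated by
$c = c_{j,m}$, and also the labels $q-\ell,\ldots,q-1$. On the
remaining labels $c$ is increasing. So $d(x_u,x_{cu})$ is at most the
number $Z$ of symbols with a discarded label. This is a binomial random
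variable with mean at most $2\ell n/q \leq 4\ell$, and thus
$\E Z^2 \leq 20\ell^2$. By Jensen's inequality
$\ME(c) \leq D^2\, \E Z^{2\theta} \leq 20D^2\ell^{2\theta}$.

Finally, $\sigma = \sigma_{j,r}$ exchanges $q/(2\ell) \geq 4$ pairs of
intervals, and at most one pair wraps around from $q-1$ to $0$. Take
any other pair, and let $N$, $N'$ be the numbers of symbols with labels
in its two intervals. A common subsequence of $x_u$ and $x_{\sigma u}$
misses all $N$ or all $N'$ of these symbols. With
$\mu = n\ell/q \geq 1$ we have $\E N = \E N' = \mu$ and
$\E(N-N')^2 = 2\mu$, so
\[
\E \min\{N,N'\} = \mu - \tfrac12 \E|N-N'| \geq
\mu - \sqrt{\mu/2} \geq \mu/4.
\]
Hence
$\E\, d(x_u,x_{\sigma u}) \geq
\frac34 \cdot \frac{q}{2\ell} \cdot \frac{\mu}{4} \geq \frac{n}{11}$.
As $2\theta \geq 1$, it follows that
$\ME(\sigma) \geq (n/11)^{2\theta}$.

Inserting these estimates into Lemma~\ref{lem:certificate} gives
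\[
\frac{K n^{2\theta}}{121} \leq
8nD^2\Big(1 + 10\sum_{j=1}^K \frac{\ell_j^{2\theta}}{\ell_{j+1}}\Big),
\]
and the theorem follows.

\section{Proof of Theorem~\ref{th:upper}}
\label{sec:upper}

As in \cite{ck-2006}, we record the positions of symbols relative to
other symbols. We certify a common subsequence by testing
neighborhoods of growing size, an idea from \cite{ekkrv-2000} which was
used for the Ulam metric in \cite{aik-2009}. Neighbors are sampled by
min-wise hashing \cite{broder-1997}.

For $j \in [k]$ the $j$-th \emph{window} of the symbol $a$ in $x$ is
\[
W_j^x(a) = \{b \in [n] : |x(b) - x(a)| \leq r_j\}.
\]
With $m_j = \min\{n,r_j+1\}$ we have $m_j \leq |W_j^x(a)| \leq 2m_j$.
Let $\omega$ consist of $k$ uniformly random linear orders of the
symbols and a standard Gaussian vector $\gamma \in \R^k$, all
independent. The \emph{witness} $w_j^x(a)$ is the first element of
$W_j^x(a)$ in the $j$-th order. It is uniformly distributed in the
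window. Put
\[
w^x(a) = \big(w_j^x(a)\big)_{j \in [k]}, \qquad
v^x(a) = \Big(\frac{2\big(x(w_j^x(a)) - x(a)\big)}{r_{j-1}}
\Big)_{j \in [k]}.
\]
We define $\varrho(x)$ as a function of $a \in [n]$, $w \in [n]^k$ and
$\omega$, with counting measure in the first two variables, by
\[
\varrho(x)(a,w,\omega) =
\begin{cases}
e^{\mathrm i\, \gamma \cdot v^x(a)} & \text{if $w = w^x(a)$,}\\
0 & \text{otherwise.}
\end{cases}
\]

Fix $x,y \in S_n$. Then
$\|\varrho(x)-\varrho(y)\|_p^p = \sum_a \E\, C(a)$, where the
expectation is over the $k$ orders and the \emph{cost} of $a$ is
\[
C(a) =
\begin{cases}
2 & \text{if $w^x(a) \neq w^y(a)$,}\\
\psi\big(v^y(a) - v^x(a)\big) & \text{otherwise,}
\end{cases}
\qquad
\psi(z) = \E\, |e^{\mathrm i\, \gamma \cdot z} - 1|^p.
\]
For $|\zeta| \leq 2$ we have $|\zeta|^p \geq |\zeta|^2/2$. This and
Jensen's inequality give
\begin{equation}
\label{eq:psi}
1 - e^{-\|z\|^2/2} \leq \psi(z) \leq \min\{2,\|z\|\}^p.
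\end{equation}
Write $\delta(a) = y(a) - x(a)$. If $w_j^x(a) = w_j^y(a) = b$, then the
$j$-th entry of $v^y(a) - v^x(a)$ is
$2(\delta(b) - \delta(a))/r_{j-1}$.

\begin{lemma}
\label{lem:contraction}
We have $\sum_a \E\, C(a) \geq d(x,y)/12$.
\end{lemma}

\begin{proof}
Call $a$ \emph{good} if, with probability greater than $3/4$, both
$w^x(a) = w^y(a)$ and $\|v^y(a) - v^x(a)\| < 1$. By \eqref{eq:psi} and
$1 - e^{-1/2} > 1/3$, a symbol which is not good has expected cost at
least $1/12$. So it suffices to show that the good symbols form a
common subsequence.

If $a$ is good, then for every $j$ fewer than a quarter of the symbols
$b \in W_j^x(a)$, hence fewer than $m_j/2$, violate
\begin{equation}
\label{eq:good}
|\delta(b) - \delta(a)| < r_{j-1}/2.
\end{equation}
Let $a,a'$ be good with $h = x(a') - x(a) > 0$, and choose $j$ with
$r_{j-1} \leq h \leq r_j$. The intersection of $W_j^x(a)$ and
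$W_j^x(a')$ occupies the positions in
$[x(a') - r_j,\, x(a) + r_j] \cap [n]$, and there are at least $m_j$ of
these. So some $b$ satisfies \eqref{eq:good} for both $a$ and $a'$.
Then $|\delta(a') - \delta(a)| < r_{j-1} \leq h$, and therefore
$y(a') - y(a) = h + \delta(a') - \delta(a) > 0$.
\end{proof}

For the upper bounds let $B$ be the complement of a longest common
subsequence, and put $t = |B| = d(x,y)$. Given the $k$ orders, call $a$
\emph{exceptional} if $a \in B$, or $w^x(a) \neq w^y(a)$, or
$w_j^x(a) \in B$ for some $j$.

\begin{lemma}
\label{lem:exceptional}
The expected number of exceptional symbols is at most $12kt$.
\end{lemma}

\begin{proof}
Fix $j$. We claim that $\sum_a \Pr[w_j^x(a) \neq w_j^y(a)] \leq 9t$.
The left hand side satisfies the triangle inequality in $x$ and $y$, so
we may assume that $y$ arises from $x$ by moving one symbol $z$. Let
$a \neq z$. Deleting $z$ from $x$ leaves the window of $a$ unchanged
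unless $a \in W_j^x(z)$, and then it changes the window by at most two
symbols. The same holds for $y$, and both deletions give the same
ordering. The two witnesses of $a$ can differ only if the first element
of $W_j^x(a) \cup W_j^y(a)$ lies in the symmetric difference of these
windows. Hence the symbols $a \neq z$ contribute at most
$2(|W_j^x(z)| + |W_j^y(z)|)/m_j \leq 8$, and the claim follows.

Furthermore,
\[
\sum_a \Pr[w_j^x(a) \in B] \leq
\sum_{b \in B} \frac{|W_j^x(b)|}{m_j} \leq 2t.
\]
The total is at most $t + 11kt \leq 12kt$.
\end{proof}

Every cost is at most $4$, so the exceptional symbols contribute at
most $48kt$. Let $a$ be not exceptional, and let $b$ be its $j$-th
witness. Then $a$ and $b$ appear in the same order in $x$ and $y$, with
the same symbols of $[n] \setminus B$ between them. All symbols between
them lie in the respective window of $a$. Thus
\[
|\delta(b) - \delta(a)| \leq N_j(a) :=
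\max\big\{|B \cap W_j^x(a)|,\, |B \cap W_j^y(a)|\big\},
\]
and consequently
\begin{equation}
\label{eq:offset}
\|v^y(a) - v^x(a)\|^2 \leq 4\sum_{j=1}^k \frac{N_j(a)^2}{r_{j-1}^2}.
\end{equation}
If $t = 1$, then $N_j(a) \leq 1$, and $N_j(a) \neq 0$ for at most
$6r_j$ symbols $a$. With \eqref{eq:psi} this proves \eqref{eq:edge}.

For general $t$ put $M(a) = \max_j N_j(a)/r_j$. We use the weak type
inequality of Hardy and Littlewood in the form
\begin{equation}
\label{eq:weak}
|\{a : M(a) > \lambda\}| \leq 12t/\lambda
\qquad \text{for all $\lambda > 0$.}
\end{equation}
To see this, consider the windows in $x$ which contain more than
$\lambda r_j$ symbols of $B$, where $r_j$ is their radius. Such a
window has at most $3r_j$ elements. A minimal subfamily with the same
union covers no symbol more than twice, so the union has at most
$6t/\lambda$ elements. The same holds in $y$, which gives
\eqref{eq:weak}.

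By \eqref{eq:offset} we have
$\|v^y(a) - v^x(a)\| \leq 2R\sqrt k\, M(a)$. So by \eqref{eq:psi} and
\eqref{eq:weak} the symbols which are not exceptional contribute at
most
\[
\sum_a \min\big\{2,\, 2R\sqrt k\, M(a)\big\}^p \leq
\int_0^2 p\lambda^{p-1}\, \frac{24R\sqrt k\, t}{\lambda}\, d\lambda
\leq \frac{96R\sqrt k\, t}{p-1}.
\]
Together with Lemma~\ref{lem:contraction} this proves \eqref{eq:upper}.

\section{Examples}
\label{sec:examples}

\subsection{Squared Euclidean Space and Sketches}
\label{ssec:squared}

We prove Theorem~\ref{th:examples}~(a). In Theorem~\ref{th:upper} take
\[
R = \lceil (\log n)^{1/8} \rceil, \qquad r_j = R^j, \qquad
k = \Big\lceil \frac{\log n}{\log R} \Big\rceil =
\Theta\Big(\frac{\log n}{\log\log n}\Big).
\]
If $p - 1 \geq (\log n)^{-1/4}$, then
$R/(p-1) = O((\log n)^{3/8}) = O(\sqrt k)$. So \eqref{eq:upper} gives
$D_p(n) = O(k)$.

For the lower bound let $Q$ be the power of two with
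$\log n \leq Q < 2\log n$. In Theorem~\ref{th:lower} take
$\theta = 1/2$, $\ell_j = Q^{j-1}$ and
$K = \lfloor \log n/\log Q \rfloor$. Then
$\sum_j \ell_j/\ell_{j+1} = K/Q \leq 1$, and hence
$D_p(n) \geq D_2(n) \geq K/11000$.

The sketch is obtained by the usual rounding. Let $\varrho$ be a map
into Euclidean space with
$d \leq \|\varrho(x)-\varrho(y)\|^2 \leq Dd$, where $D = D_2(n)$. Given
the threshold $t$, choose a standard Gaussian vector $\gamma$ and a
uniform $\xi \in [0,2]$, and store the parity of
\[
\Big\lfloor \frac{\gamma \cdot \varrho(x)}{10\sqrt{Dt}} + \xi
\Big\rfloor.
\]
The bits of $x$ and $y$ differ with probability
$\E \operatorname{dist}(Z,2\Z)$, where $Z$ is a centered Gaussian with
standard deviation $\|\varrho(x)-\varrho(y)\|/(10\sqrt{Dt})$. This
probability is at most $1/10$ if $d(x,y) \leq t$. If $d(x,y) > 100Dt$,
then the standard deviation is at least $1$, and the Fourier series of
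$\operatorname{dist}(\cdot,2\Z)$ shows that the probability is at least
$\frac12(1 - e^{-\pi^2/2}) > 1/3$. A constant number of independent
bits separates the two cases. Optimality is the result of
\cite{ak-2010} quoted in Section~\ref{sec:results}.

\begin{remark}
\label{rem:l1}
The integral at the end of Section~\ref{sec:upper} diverges for
$p = 1$, and the order of $D_1(n)$ remains open. However, $L_p$ embeds
isometrically into $L_1$ for $1 \leq p \leq 2$. Taking
$p = 1 + (\log n)^{-1/4}$, we see that a subset of $S_n$ embeds into
$\ell_1$ with distortion $O(\log n/\log\log n)$ whenever its nonzero
distances differ by a factor of at most $2^{(\log n)^{1/4}}$. So a
better lower bound for $\ell_1$ would have to use a wider range of
distances.
\end{remark}

\subsection{Euclidean Space}
\label{ssec:euclidean}

We prove Theorem~\ref{th:examples}~(b). In Theorem~\ref{th:lower} take
$\theta = 1$, $\ell_1 = 8$ and $\ell_{j+1} = \ell_j^3$. This allows
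$K = \Omega(\log\log n)$, and
$\sum_j \ell_j^2/\ell_{j+1} = \sum_j 1/\ell_j \leq 1$. Hence
$c_2(S_n,d)^2 = \Omega(n\log\log n)$.

In Theorem~\ref{th:upper} take $p = 2$, $r_1 = 2$ and
$r_{j+1} = r_j^2$, so that $k = O(\log\log n)$ suffices. By
\eqref{eq:edge} every edge is mapped to a segment of length at most
$\sqrt{96k}$. Since $d$ is a shortest path metric and $d \leq n$, we
get from \eqref{eq:upper} that
\[
\frac{d(x,y)}{\sqrt{12n}} \leq \|\varrho(x)-\varrho(y)\| \leq
\sqrt{96k}\, d(x,y).
\]
So the lower bound is attained up to a constant factor.

\subsection{Locality Sensitive Hashing}
\label{ssec:lsh}

We prove Theorem~\ref{th:examples}~(c). Once more we use the
decomposition \eqref{eq:decomposition}, this time to reduce the problem
to one about polynomials. Write
$\kappa(x,y) = \varrho(x) \cdot \varrho(y)$. Then
$\|\varrho(x)\| \leq 1$ by \eqref{eq:lsh}. Put
\[
h = \lceil (\log n)^{2/3} \rceil, \quad m = 2^h, \quad
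b = 2^{\lceil 3(\log n)/h \rceil}, \quad
K = \lceil 12(\log n)/h \rceil.
\]
The labels are the words in $\Sigma = \Z_b^h$, ordered
lexicographically. We have $n^3 \leq |\Sigma| \leq 2^h n^3$.

For $S \subseteq [h]$ let $\varepsilon_i = 1$ if $i \in S$ and
$\varepsilon_i = -1$ otherwise. A \emph{shift pattern} $g$ assigns an
element $g_w \in \Z_b$ to every word $w$ of length less than $h$. It
defines a permutation $\pi_{g,S}$ of $\Sigma$ by
\[
\pi_{g,S}(\lambda)_i =
\varepsilon_i \lambda_i + g_{\lambda_1 \ldots \lambda_{i-1}} \pmod b.
\]
If $g$ is uniformly random, then $\pi_{g,S}(\lambda)$ is uniform in
$\Sigma$ for every $\lambda$.

Choose shift patterns $g^1,\ldots,g^m$, and for each symbol $a$ a label
$u_a \in \Sigma$ and a \emph{class} $c_a \in [m]$, all uniformly and
independently. Give $a$ the second label
\[
z_a = \big(c_a,\, \pi_{g^{c_a},S}(u_a)\big) \in [m] \times \Sigma,
\]
where $[m] \times \Sigma$ is again ordered lexicographically. We study
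\[
\Phi(S) = \E\, \kappa(x_u,x_z).
\]

\begin{lemma}
\label{lem:lcs}
If $S = [h]$, then $\lcs(x_u,x_z) \geq n/(m2^h)$. For any $S$, if the
labels $u_a$ are distinct, then $\lcs(x_u,x_z) \leq m2^h b^{|S|}$.
\end{lemma}

\begin{proof}
Fix a class $c$. For a word $w$ let $L(w)$ be the largest size of a
common subsequence among the symbols of class $c$ whose label $u_a$
begins with $w$. If $w$ has length $h$, then $L(w)$ is the number of
these symbols. If $w$ has length $i-1 < h$, group them by the $i$-th
letter $e$ of $u_a$. The groups are ordered by $e$ in $x_u$, and by
$\varepsilon_i e + g^c_w \bmod b$ in $x_z$.

For $i \in S$ this map of $e$ is increasing on each of two intervals
which partition $\Z_b$. Hence
$\frac12 \sum_e L(we) \leq L(w) \leq b \max_e L(we)$. For $i \notin S$
it is decreasing on each of two such intervals. Then a common
subsequence meets at most two groups, and $L(w) \leq 2\max_e L(we)$.
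The first claim follows by induction for the largest class, and the
second by induction and summation over the classes.
\end{proof}

\begin{lemma}
\label{lem:degree}
There is a multilinear polynomial $P$ of degree at most $K$ in the
indicator vector of $S$ with $|\Phi(S) - P(S)| \leq 1/n$ for all
$S \subseteq [h]$.
\end{lemma}

\begin{proof}
Define $F(u) = \varrho(x_u)$ on $\Sigma^n$ and $F'(z) = \varrho(x_z)$
on $([m] \times \Sigma)^n$. Both have norm at most $1$. For
$g = (g^1,\ldots,g^m)$ define
\[
V_g : L_2(\Sigma) \to L_2([m] \times \Sigma), \qquad
(V_g\varphi)(c,\lambda) = \varphi\big(\pi_{g^c,S}^{-1}(\lambda)\big).
\]
This is an isometry which preserves constants and means, so
$V_g^{\otimes n}$ respects \eqref{eq:decomposition}. Given $g$, the
vector $z$ is uniformly distributed and determines $u$. Hence
\[
\Phi(S) = \E_g \langle V_g^{\otimes n}F, F' \rangle =
\sum_A \E\big[F_A(u) \cdot F'_A(z)\big].
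\]
Let $P(S)$ be the sum of the terms with $|A| \leq K$.

First we bound the degree of $P$. Fix $A$ with $|A| \leq K$ and fix the
labels $(u_a)_{a \in A}$. Call $i \in [h]$ \emph{branching} if two of
these labels first differ in the $i$-th letter. Fewer than $K$ indices
are branching, since it is enough to compare lexicographic neighbors.
Suppose that $i$ is not branching. Then all of these labels with a
given prefix $w$ of length $i-1$ have the same $i$-th letter $e_w$.
Replacing $\varepsilon_i$ by $-\varepsilon_i$ and each $g^c_w$ by
$g^c_w + 2\varepsilon_i e_w$ leaves $(z_a)_{a \in A}$ unchanged, and it
preserves the distribution of $g$. So the conditional expectation of
$F_A(u) \cdot F'_A(z)$ depends on fewer than $K$ of the signs
$\varepsilon_i$. Averaging over the labels does not raise the degree.

Now we bound the error. Put $G = \sum_{|A| > K} F_A$, and let $\bar g$
be an independent copy of $g$. By the Cauchy-Schwarz inequality
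\[
|\Phi(S) - P(S)|^2 \leq \|\E_g V_g^{\otimes n}G\|^2 =
\E \langle M^{\otimes n}G, G \rangle,
\qquad M = V_{\bar g}^* V_g.
\]
Here $M = \frac1m \sum_c T_c$ with
$T_c\varphi = \varphi \circ \pi_{g^c,S}^{-1} \circ \pi_{\bar g^c,S}$.
The permutation matrices $T_c$ are independent. Their expectation is
the projection $\Pi$ onto the constants, and $\|T_c - \Pi\| \leq 1$.

As for random Cayley graphs \cite{ar-1994}, $M$ is close to $\Pi$ with
high probability. We use the matrix Hoeffding inequality
\cite[Theorem 1.3]{tropp-2012}, applied to self-adjoint dilations: if
$X_1,\ldots,X_m$ are independent $N \times N$ matrices with mean zero
and norm at most $1$, then
$\Pr[\|\sum_c X_c\| \geq \tau] \leq 2Ne^{-\tau^2/(8m)}$. It gives
\[
\Pr\big[\|M - \Pi\| \geq m^{-1/4}\big] \leq 2|\Sigma|e^{-\sqrt m/8}.
\]
On the component belonging to $A$, the operator $M^{\otimes n}$ has
norm at most $\|M - \Pi\|^{|A|} \leq 1$. Therefore
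\[
|\Phi(S) - P(S)|^2 \leq m^{-K/4} + 2|\Sigma|e^{-\sqrt m/8}
\leq n^{-2},
\]
because $m^{-K/4} \leq n^{-3}$ and $\sqrt m = 2^{h/2}$ grows faster
than $\log n$.
\end{proof}

It remains to interpolate, in the spirit of approximate
inclusion-exclusion \cite{ln-1990}. Two labels $u_a$ coincide with
probability at most $n^2/|\Sigma| \leq 1/n$. So for $|S| \leq K$,
inequality \eqref{eq:lsh} and the two lemmas give
\[
0 \leq \Phi(S) \leq \frac{m2^h b^K + 1}{n}, \qquad
|P(S)| \leq \frac{2m2^h b^K}{n}.
\]
As $P$ has degree at most $K$, M\"obius inversion shows that
\[
P([h]) = \sum_{|T| \leq K}\; \sum_{S \subseteq T}
(-1)^{|T \setminus S|} P(S),
\]
and this sum has at most $(2h+1)^K$ terms. On the other hand,
\eqref{eq:lsh} and Lemma~\ref{lem:lcs} bound $\Phi([h])$ from below.
Together,
\[
\frac{1}{Dm2^h} \leq \Phi([h]) \leq \frac{3(2h+1)^K m2^h b^K}{n}.
\]
Since $m = 2^h$, this means
\[
\log\frac{n}{D} \leq 2 + 4h + K\big(\log b + \log(2h+1)\big).
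\]
Both $K$ and $\log b$ are $O((\log n)^{1/3})$, so the right hand side
is $O((\log n)^{2/3})$. This completes the proof of
Theorem~\ref{th:examples}.

\begin{thebibliography}{99}

\bibitem{ar-1994}
N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders},
Random Structures Algorithms \textbf{5} (1994), 271--284.

\bibitem{aik-2009}
A. Andoni, P. Indyk and R. Krauthgamer, \emph{Overcoming the $\ell_1$
non-embeddability barrier: algorithms for product metrics}, In
\emph{20th ACM-SIAM Symposium on Discrete Algorithms}, 865--874, 2009.

\bibitem{ak-2010}
A. Andoni and R. Krauthgamer, \emph{The computational hardness of
estimating edit distance}, SIAM J. Comput. \textbf{39} (2010),
2398--2429.

\bibitem{bi-1984}
E. Bannai and T. Ito, \emph{Algebraic combinatorics I: Association
schemes}, Benjamin/Cummings, 1984.

\bibitem{broder-1997}
A.Z. Broder, \emph{On the resemblance and containment of documents}, In
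\emph{Compression and Complexity of Sequences}, 21--29, 1997.

\bibitem{ck-2006}
M. Charikar and R. Krauthgamer, \emph{Embedding the Ulam metric into
$\ell_1$}, Theory Comput. \textbf{2} (2006), 207--224.

\bibitem{cgkt-2026}
F. Chierichetti, M. Giacchini, R. Kumar and E. Tani, \emph{On the LSH
distortion of Ulam and Cayley similarities}, arXiv:2605.11921, 2026.

\bibitem{ckpt-2019}
F. Chierichetti, R. Kumar, A. Panconesi and E. Terolli, \emph{On the
distortion of locality sensitive hashing}, SIAM J. Comput. \textbf{48}
(2019), 350--372.

\bibitem{enflo-1969}
P. Enflo, \emph{On the nonexistence of uniform homeomorphisms between
$L_p$-spaces}, Ark. Mat. \textbf{8} (1969), 103--105.

\bibitem{ekkrv-2000}
F. Erg\"un, S. Kannan, R. Kumar, R. Rubinfeld and M. Viswanathan,
\emph{Spot-checkers}, J. Comput. System Sci. \textbf{60} (2000),
717--751.

\bibitem{llr-1995}
N. Linial, E. London and Y. Rabinovich, \emph{The geometry of graphs
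and some of its algorithmic applications}, Combinatorica \textbf{15}
(1995), 215--245.

\bibitem{ln-1990}
N. Linial and N. Nisan, \emph{Approximate inclusion-exclusion},
Combinatorica \textbf{10} (1990), 349--365.

\bibitem{odonnell-2014}
R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge
University Press, 2014.

\bibitem{schoenberg-1938}
I.J. Schoenberg, \emph{Metric spaces and positive definite functions},
Trans. Amer. Math. Soc. \textbf{44} (1938), 522--536.

\bibitem{tropp-2012}
J.A. Tropp, \emph{User-friendly tail bounds for sums of random
matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{vallentin-2008}
F. Vallentin, \emph{Optimal distortion embeddings of distance regular
graphs into Euclidean spaces}, J. Combin. Theory Ser. B \textbf{98}
(2008), 95--104.

\end{thebibliography}

\end{document}
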